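\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Teo}{Theorem}
\newtheorem{Pro}{Proposition}[subsection]
\newtheorem{Lem}[Pro]{Lemma}
\newenvironment{Dem}[1][Proof]{\par\noindent\textit{#1}: }{\hfill$\Box$\par\medskip}
\newenvironment{Rmqs}{\par\medskip\noindent\emph{\underline{Remarks}:}\par\noindent}{\par\medskip}

\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\SU}{\mathcal{SU}_C}
\newcommand{\Fl}{\mathbf F}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
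\DeclareMathOperator{\codim}{codim}
\newcommand{\sExt}{\mathcal Ext}
\newcommand{\sHom}{\mathcal Hom}

\title{On Coble duality in arbitrary rank and genus,\\ and the Schottky problem for theta divisors of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to find the part of Coble duality that persists in arbitrary rank and genus. The Jacobian of a curve and its moduli space of vector bundles map to dual projective spaces. We show that each can be recognized from the singularities of the hyperplane sections it cuts on the other. We begin with the known results that lead to this statement.

Let $C$ be a smooth connected projective complex curve of genus $g\ge2$, with canonical bundle $K$, and let $r\ge 2$. Put $J=\Pic^{g-1}(C)$, let $\Theta\subset J$ be the theta divisor, and let $\varphi:J\to|r\Theta|^*$ be the natural map. The moduli space $\SU(r)$ of semistable bundles of rank $r$ and trivial determinant has dimension
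\[ n=(r^2-1)(g-1). \]
It maps to the dual projective space by the theta map
\[ \theta:\SU(r)\dashrightarrow|r\Theta|,\qquad E\mapsto\Theta_E=\{\xi\in J\mid h^0(E\otimes\xi)>0\}. \]

\begin{Teo}\label{known}\textnormal{ }\\
a) \textnormal{(Ortega \cite{O}; see also \cite{Ng}.)} For $g=2$ and $r=3$, the dual variety of the branch sextic of the double cover $\theta$ is the Coble cubic, whose singular locus is $\varphi(J)$.\\
b) \textnormal{(Narasimhan--Ramanan \cite{NR2}, Pauly \cite{P}.)} For $g=3$, $r=2$ and $C$ non-hyperelliptic, the image of $\theta$ is the Coble quartic. Its dual variety is again a Coble quartic, with singular locus $\varphi(J)$.
\end{Teo}

Both statements concern hypersurfaces of small degree, and in general the image of $\theta$ has large codimension. To describe it is a problem of Schottky type: which divisors are theta divisors of vector bundles? In rank one there is a classical answer.

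\begin{Teo}\label{AM}\textnormal{(Andreotti--Mayer \cite{AM}.)}
For $g\ge4$, the closure of the Jacobian locus is an irreducible component of the locus of principally polarized abelian varieties with $\dim\Sing\Theta\ge g-4$.
\end{Teo}

Let $\M$ be the moduli stack of all bundles of rank $r$ with trivialized determinant, and let $\LL$ be the determinant line bundle. Then $|\LL|=|r\Theta|^*$, and $\varphi(\xi)$ is the divisor $\Theta_\xi=\{E\mid h^0(E\otimes\xi)>0\}$. Our first result holds for every curve and every rank.

\begin{Teo}\label{A}
Let $g\ge2$ and $r\ge2$. For a divisor $X\in|\LL|$ the following are equivalent:\\
a) $X=\Theta_\xi$ for some $\xi\in J$;\\
b) $\Sing X$ has a component of codimension at most $4$ in $\M$;\\
c) $X$ is not locally factorial;\\
d) the scheme of Hecke lines contained in $X$ and passing through a general point of $X$ is not integral.
\end{Teo}

Thus $\varphi(J)$ is exactly the set of hyperplanes having contact with $\M$ in codimension at most $4$. The next theorem identifies the dual variety of the moduli space. Write $\overline M\subset|r\Theta|$ for the closure of the image of $\theta$.

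\begin{Teo}\label{B}
Let $C$ be non-hyperelliptic of genus $g\ge4$, let $r\ge2$, and let $E\in\SU(r)$ be general.\\
a) The map $\theta$ is an immersion at $E$. The embedded tangent space of $\overline M$ at $\Theta_E$ consists of the divisors of $|r\Theta|$ which contain $\Sing\Theta_E$.\\
b) The dual variety $\overline M{}^*$ is the closure of the union of the linear spans of the sets $\varphi(\Sing\Theta_E)$. These spans have dimension $r^g-2-n$.\\
c) The variety $\overline M{}^*$ is singular along $\varphi(J)$.
\end{Teo}

The last result exchanges the roles of $J$ and $\M$ in Theorem \ref{A}, and is the analogue of Theorem \ref{AM} in higher rank. Let $\mathcal P$ be the projective bundle over the Siegel half-space whose points are the pairs $(A,D)$, with $(A,\Theta_A)$ principally polarized of dimension $g$ and $D\in|r\Theta_A|$. Define $\Sigma\subset\mathcal P$ by the condition
\[ \dim\Sing D\ge g-4\quad\text{if } g\ge5,\qquad\qquad \#\Sing D\ge 2r^4\quad\text{if } g=4. \]
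A marking of $C$ allows us to regard $(J,\Theta_E)$ as a point of $\mathcal P$.

\begin{Teo}\label{C}
Under the hypotheses of Theorem \ref{B}, the pair $(J,\Theta_E)$ lies in $\Sigma$. Near this point $\Sigma$ is a manifold of dimension $3g-3+n$, and it consists of theta divisors of vector bundles on curves. In particular $\overline M$ is an irreducible component of the closure of $\Sigma\cap|r\Theta|$.
\end{Teo}

\begin{Rmqs}
1) The non-stable bundles have codimension $(r-1)(g-1)$ in $\M$. When this number is at least $5$, one may replace $\M$ in Theorem \ref{A} by the smooth variety of stable bundles.\\
2) We do not compute the dimension or the degree of $\overline M{}^*$, and our arguments do not give a new proof of Theorem \ref{known}. As in Theorem \ref{AM}, other components of $\Sigma$ are not excluded.\\
3) The singularities of $\Theta_\xi$ and $\Theta_E$ are studied in \cite{La}, \cite{CT} and \cite{HH}. Brivio--Verra \cite{BV} and Hitching--Hoff \cite{HH} recover a general bundle from its theta divisor on a general curve of large genus. Our question is a different one, namely which divisors occur.
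\end{Rmqs}

\noindent{\it Sketch of the proofs.}\medskip

Theorem \ref{A} rests on the Hecke lines of Narasimhan and Ramanan \cite{NR1}. We use their tangent directions, as Hwang and Ramanan do in \cite{HR}. A section of $\LL$ has degree one on such a line, so every Hecke line through a singular point of $X$ lies in $X$. If $\Sing X$ has codimension at most $4$, we show that these lines sweep out $X$. The Hessian along $\Sing X$ is then a quadric of rank $3$ or $4$, and its rulings force a factorization of the conormal vector of $X$ at a general point. One of the two factors gives the line bundle $\xi$.

For Theorems \ref{B} and \ref{C} we regard $E$ as a sheaf on the Abel--Jacobi curve. Its Fourier transform is a sheaf of rank one on $\Theta_E$. We prove that this sheaf follows every first order deformation of $\Theta_E$ which preserves the singularities, and then we invert the transform. The idea of recovering the curve from a deformation of its transform goes back to the work of Kempf \cite{K} and Mukai \cite{M1} on Picard bundles. In rank one, the infinitesimal form of Theorem \ref{AM} is Green's theorem \cite{Gr}, and its relation to deformations of $\Theta$ is developed in \cite{SV}.\medskip

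\noindent{\it Organization of the paper.}\medskip

Section 1 collects the facts on theta functions and Hecke lines that we need. Section 2 proves Theorem \ref{A}. Section 3 treats the theta divisor of a general bundle and ends with the proofs of Theorems \ref{B} and \ref{C}.

\section{Preliminaries}

\subsection{Background}\label{back}

The stack $\M$ is smooth and irreducible of dimension $n$, its regular functions are constant, and $\Pic\M=\mathbb Z\LL$ (\cite{BL}, \cite{LS}). Hence every $X\in|\LL|$ is integral. The determinant of the cohomology of $E\otimes\xi$ gives an equation $\theta_\xi\in H^0(\M,\LL)$ of $\Theta_\xi$. By \cite{BNR} and \cite{BL} there is an isomorphism
\[ H^0(\M,\LL)\simeq H^0(J,\OO(r\Theta))^* \]
under which $\theta_\xi$ represents $\varphi(\xi)$. In particular the $\theta_\xi$ span $H^0(\M,\LL)$. The group $\Pic^0(C)[r]$ acts on $\M$ by tensor product. Since the Heisenberg representation is irreducible, this group preserves no proper non-empty linear subspace of $|\LL|$.

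Local properties of stacks are tested on smooth charts. The tangent space of $\M$ at $E$ is $H^1(\End_0E)$. Its dual is $H^0(\End_0E\otimes K)$, whose elements we call \emph{Higgs fields}. Suppose that $E$ is deformed by applying $1+\eps a$ to its lattice of sections at a point $x$, with $a$ meromorphic and traceless. The pairing of this deformation with $\psi$ is $\Res_x\tr(a\psi)$, up to a universal sign. An integral closed substack of codimension $c$ has, at a general point, a conormal space which is a $c$-dimensional space of Higgs fields.

\subsection{Hecke lines}\label{hecke}

An \emph{elementary transform} of $E$ at $x\in C$ is a bundle $E'$, identified with $E$ over $C\smallsetminus x$, such that $E\cap E'$ has colength one in both $E$ and $E'$. Any two points of $\M$ become isomorphic over the affine curve $C\smallsetminus x$. The theorem of elementary divisors therefore gives:
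\begin{equation}\label{chain}
\text{any two points of $\M$ are joined by a chain of elementary transforms at $x$.}
\end{equation}

Let $F\subset G$ be bundles with $\det F=\OO(-x)$ and $G/F\simeq\CC_x^2$. The bundles strictly between $F$ and $G$ form a family parametrized by $\PP^1$, called a \emph{Hecke line} at $x$. The Hecke lines through $E$ are parametrized by the bundle $\Fl_E\to C$ of flags (line $\subset$ hyperplane) in the fibres of $E$. Each elementary transform of $E$ lies on one of them.

Such a flag is the pair (image, kernel) of a nilpotent endomorphism $v$ of $E_x$ of rank one. Choose a frame of $E$ and a coordinate $z$ at $x$, and put
\[ E_v=(1+v/z)E. \]
Then $t\mapsto E_{tv}$ parametrizes the Hecke line minus one point. We denote its tangent vector at $t=0$ again by $v$. For $\psi=(\psi_0+\psi_1z+\cdots)dz$ we have $\psi(v)=\tr(\psi_0v)$.

This identifies the Higgs fields with the global sections of a line bundle $\OO(1)$ on $\Fl_E$. On a fibre, $\OO(1)$ has type $(1,1)$ if $r\ge3$ and degree $2$ if $r=2$. So its divisors on a fibre have at most two components. We write $\dv\psi\subset\Fl_E$ for the divisor of $\psi\neq0$. It contains the fibre over $x$ if and only if $\psi(x)=0$.

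\begin{Lem}\label{factor}
Suppose that $\psi$ has no zero on $C$ and that $\dv\psi$ is not integral. Then $\psi$ is the traceless part of $u\otimes u^*$, where $u\in H^0(E\otimes\xi)$ and $u^*\in H^0(E^*\otimes K\xi^{-1})$ for some line bundle $\xi$. Moreover $\dv\psi$ is the sum of the two prime divisors $\{vu=0\}$ and $\{u^*v=0\}$.
\end{Lem}
\begin{Dem}
The group $\Pic\Fl_E$ is generated by $\Pic C$ and the two tautological classes, which coincide if $r=2$. Each component of $\dv\psi$ dominates $C$, so its type on the fibres is non-negative and non-zero. Thus there are two components, of types $(1,0)$ and $(0,1)$, or both of degree one if $r=2$. Their equations are sections $u,u^*$ as stated, and their product is $v\mapsto\tr((u\otimes u^*)v)$.
\end{Dem}

\begin{Lem}\label{affine}
Let $v,v'$ be as above, at distinct points of $C$, and let $E_{tv,t'v'}$ be obtained by making both modifications. Every $s\in H^0(\M,\LL)$ pulls back to a polynomial $s(t,t')$ of degree at most one in each variable.
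\end{Lem}
\begin{Dem}
The pull-back of $\LL$ to $\mathbb A^2$ has a trivialization, unique up to a constant. So we may assume that $s=\theta_\xi$. All the bundles of the family contain a fixed bundle $F$ with colength two. The cohomology of $E_{tv,t'v'}\otimes\xi$ is computed by adding two columns to a constant matrix which computes that of $F\otimes\xi$. One of these columns is affine in $t$, and the other is affine in $t'$. Take the determinant.
\end{Dem}

Let $S\subset\M$ be an integral closed substack. Denote by $S_x$ the closure of the set of elementary transforms at $x$ of points of $S$, and by $S'$ the closure of $\bigcup_xS_x$. Both are irreducible. Their general points are of the form $E_v$, with $E\in S$ and $v$ general.

\begin{Lem}\label{conormal}
Let $U$ be the conormal space of $S$ at $E$, and identify $E$ with $E_v$ over $C\smallsetminus x$.\\
a) A conormal vector of $S_x$ at the general point $E_v$ is an element $\psi\in U$ satisfying $\tr(\psi_0v)=0$ and $[\psi_0,v]=\tr(\psi_1v)\,v$.\\
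b) A conormal vector of $S'$ at the general point $E_v$ is an element $\psi\in U$ satisfying $[\psi_0,v]=0$ and $\tr(\psi_1v)=0$.
\end{Lem}
\begin{Dem}
In either case, regard the conormal vector as a meromorphic Higgs field $\psi$ on $E$. The group $SL_r(\CC[[z]])$ permutes the elementary transforms of $E$ at $x$. So $\Res_x\tr(a\psi)=0$ for every regular traceless $a$, and $\psi$ is regular on $E$.

A first order deformation of $E$ inside $S$ can be obtained by changing the lattice at a point $y\ne x$. The same change deforms $E_v$ inside $S_x$, and both pairings with $\psi$ are given by the same residue at $y$. Hence $\psi\in U$.

Since $v\psi v=\tr(\psi v)v$, the matrix of $\psi$ in a frame of $E_v$ is
\begin{equation}\label{conj}
(1-v/z)\,\psi\,(1+v/z)=\psi+\frac{[\psi,v]}z-\frac{\tr(\psi v)\,v}{z^2}.
\end{equation}
Its regularity gives the equations in a). In case b) we may also move the point $x$. This is the deformation with $a=v/z^2$, and it gives $\tr(\psi_1v)=0$.
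\end{Dem}

\section{Proof of the characterization of the Jacobian}

In this section $X\in|\LL|$ is the divisor of a section $s$. At a smooth point $E$ of $X$, the differential $ds(E)$ is a non-zero Higgs field, defined up to a scalar.

\subsection{The Hecke lines contained in $X$}

Let $\Fl\to\M\times C$ be the flag bundle whose fibre over $E$ is $\Fl_E$. It parametrizes Hecke lines with a marked point. Forgetting the point makes it a $\PP^1$-bundle $\pi$ over the stack of Hecke lines.

Let $\mathcal I\subset\Fl|_X$ be the closed locus where the line is contained in $X$. By Lemma \ref{affine}, its fibre over a smooth point $E$ of $X$ is $\dv ds(E)$. This is the scheme in Theorem \ref{A} d). As $\mathcal I$ is an inverse image under $\pi$,
\begin{equation}\label{sat}
\text{each irreducible component of $\mathcal I$ is a union of fibres of $\pi$.}
\end{equation}

\begin{Lem}\label{nozero}
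For $E$ general in $X$, the Higgs field $ds(E)$ has no zero on $C$.
\end{Lem}
\begin{Dem}
Otherwise there is an irreducible closed substack $R\subset X\times C$ of codimension one, dominating $X$, on which $ds(E)(x)=0$. The part of $\Fl$ above $R$ lies in $\mathcal I$ and has codimension one in the irreducible stack $\Fl|_X$. Since $\mathcal I\ne\Fl|_X$, it is a component of $\mathcal I$.

By (\ref{sat}), if $(E,x)\in R$ then $(E',x)\in R$ for every elementary transform $E'$ of $E$ at $x$. Now (\ref{chain}) gives $X=\M$, which is absurd.
\end{Dem}

\begin{Pro}\label{dtoa}
If $\dv ds(E)$ is not integral for $E$ general in $X$, then $X=\Theta_{\xi'}$ for some $\xi'\in J$.
\end{Pro}
\begin{Dem}
By Lemmas \ref{nozero} and \ref{factor} we can write $\dv ds(E)=D_1+D_2$, where the $D_i$ are defined by non-zero sections of $E\otimes\xi$ and $E^*\otimes K\xi^{-1}$. On a small open subset of a chart of $X$ we can label the two components so that $\xi$ is a holomorphic function of $E$. We claim that this function is constant.

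If $D_1=D_2$, then $r=2$ and $\xi^2=K$, and the claim holds. Suppose $D_1\ne D_2$. Assign $\xi$ to the general points of $D_1$, and $K\xi^{-1}$ to those of $D_2$. This defines a rational map to $\Pic C$ on each component of $\mathcal I$ dominating $X$. By (\ref{sat}) these components are ruled by the fibres of $\pi$, and the map is constant on those rational curves. Hence $d\xi(v)=0$ for all $v\in D_1\cup D_2$.

Each coordinate of $d\xi$ is a linear form on $\ker ds(E)$, so it extends to a Higgs field. This field vanishes on the reduced divisor $\dv ds(E)$, so it is a multiple of $ds(E)$. Thus $d\xi=0$, which proves the claim.

It follows that $h^0(E\otimes\xi)>0$ and $h^1(E\otimes\xi)>0$ on all of $X$. If $\deg\xi\le g-1$, add an effective divisor to $\xi$ to obtain $\xi'\in J$. If $\deg\xi>g-1$, subtract one. In the first case $h^0(E\otimes\xi')>0$ on $X$, and in the second $h^1(E\otimes\xi')>0$. So $X\subset\Theta_{\xi'}$, and both divisors are integral.
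\end{Dem}

\subsection{The lines through the singular locus}\label{sing}

Suppose now that $\Sing X$ has a component $S$ of codimension $c\le4$ in $\M$. Let $E$ be a general point of $S$, and let $U$ be the conormal space there. By Lemma \ref{affine}, all Hecke lines through points of $S$ lie in $X$. That is, $S'\subset X$.

\begin{Pro}\label{sweep}
We have $S'=X$.
\end{Pro}
\begin{Dem}
Assume that $\codim S'\ge2$.

\smallskip\noindent{\it Step 1. We have $c=4$ and $\codim S'=2$, and the elements of $U$ are proportional over $\CC(C)$.}
Let $Y\subset U^*$ be the closure of the set of linear forms $\psi\mapsto\psi(v)$, as $x$ and $v$ vary. It is an irreducible cone which spans $U^*$. The equations in Lemma \ref{conormal} b) say that $\psi$ annihilates the tangent space of $Y$ at a general point. Hence
\[ 2\le\codim S'\le c-\dim Y. \]
If $\dim Y\le1$, then $Y$ is linear and $c=\dim Y$, a contradiction. So $\dim Y=2$, $c=4$ and $\codim S'=2$.

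Thus $U$ maps $\Fl_E$ rationally onto a curve spanning $\PP^3$, which has degree at least $3$. This map is constant on the general fibre of $\Fl_E\to C$. Indeed, otherwise a general element of $U$ would cut on that fibre a divisor with at least three components. Therefore $U=V\rho$, where $\rho$ is a rational Higgs field and $V\subset\CC(C)$ has dimension $4$.

\smallskip\noindent{\it Step 2. The conormal vectors of $S'$ are nilpotent of rank at most one at every point of $C$.}
Take $x$ and $v$ general, so that $\tr(\rho(x)v)\ne0$. For $\psi=a\rho$, the first equation of Lemma \ref{conormal} a) gives $a(x)=0$. The second then gives $a'(x)=0$. These two conditions are independent on $V$. So $\codim S_x\le2$, and $S_x=S'$ for general $x$.

By (\ref{conj}), the value at $x$ of such a $\psi$, as a Higgs field on $E_v$, is $-\tr(\psi_2v)v$. Let $\Lambda$ be the conormal bundle of the smooth locus of $S'$. It is irreducible of dimension $n$. We have shown that, for general $x$, the general member of $\Lambda$ is nilpotent of rank at most one at $x$. This is a closed condition, so it holds on $\Lambda\times C$.

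Moreover, a general fibre of $\Lambda$ is a two-dimensional space of sections of a line subbundle of $\End_0E_v\otimes K$. This line bundle has positive degree, so a general member of $\Lambda$ has a zero.

\smallskip\noindent{\it Step 3. The rank is two.}
By Step 2, a general point $(E',\psi)$ of $\Lambda$ is given by a flag of subbundles $L\subset H\subset E'$, with $L$ and $Q=E'/H$ of rank one, together with a non-zero map $Q\to L\otimes K$ having $d>0$ zeros. Let $\mathcal N$ be the stack of all such data, with the degrees of $L$ and $Q$ fixed.

Let $\mathfrak p\subset\End_0E'$ be the subbundle preserving the flag. The stack of flagged bundles is smooth of dimension $-\chi(\mathfrak p)=n+\chi(\End_0E'/\mathfrak p)$. The line bundle $Q^{-1}LK$ defines a smooth map from it to the Picard stack, which has dimension $g-1$. The stack $\mathcal N$ is the base change of this map to $C^{(d)}$.

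The quotient $\End_0E'/\mathfrak p$ is filtered by $\sHom(L,H/L)$, $\sHom(H/L,Q)$ and $\sHom(L,Q)$. Since $\deg Q-\deg L=2g-2-d$, we get
\[ \chi(\End_0E'/\mathfrak p)=-(r-2)d+(g-1-d),\qquad\text{so}\qquad\dim\mathcal N=n-(r-2)d. \]
The flag is determined by $\psi$, so $\dim\mathcal N\ge\dim\Lambda=n$. Hence $r=2$.

\smallskip\noindent{\it Step 4. Conclusion.}
For $r=2$, the pairs formed by $L$ and a divisor of $|L^2K|$ make up an \'etale cover of $C^{(d)}$. This cover is connected because $d>0$. The stack $\mathcal N$ is smooth over it with irreducible fibres, so $\mathcal N$ is irreducible of dimension $n$. Thus $\mathcal N$ and $\Lambda$ have the same closure.

The group $\Pic^0(C)[2]$ preserves $\mathcal N$, so it preserves $S'$. The sections of $\LL$ vanishing on $S'$ then form a non-zero invariant subspace. By \S\ref{back}, every $\theta_\xi$ vanishes on $S'$. But a semistable bundle of rank two and degree zero has a theta divisor \cite{R}, and the unstable bundles have codimension $g+1\ge3$. This contradicts $\codim S'=2$.
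\end{Dem}

\subsection{The Hessian}

We keep the hypothesis and notation of \S\ref{sing}.

\begin{Pro}\label{btod}
For $E'$ general in $X$, the divisor $\dv ds(E')$ is not integral.
\end{Pro}
\begin{Dem}
Let $q$ be the Hessian bilinear form of $s$ at $E$. Since $ds$ vanishes along $S$, we have $q\in\mathrm{Sym}^2U$. Lemma \ref{affine} gives
\[ q(v,v)=0,\qquad s(t,t')=tt'\,q(v,v'). \]
Differentiate in $t'$ at $(1,0)$. We find that the Higgs fields $ds(E_v)$ and $q(v,\cdot)$ agree over $C\smallsetminus x$, up to a non-zero scalar.

By Proposition \ref{sweep}, $E'=E_v$ is a general point of the reduced divisor $X$. So $q\ne0$. The quadric $q$ vanishes on the irreducible variety $\Fl_E$, and no non-zero element of $U$ does. Hence $q$ has rank $3$ or $4$.

Write the quadric as $\alpha\delta-\beta\gamma$. Here $\alpha,\beta,\gamma,\delta\in U$ are independent, except that $\beta=\gamma$ in rank $3$. On $\Fl_E$ we obtain the non-constant rational functions
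\[ f_1=\alpha/\beta=\gamma/\delta,\qquad f_2=\alpha/\gamma=\beta/\delta. \]
For $v$ general, $q(v,\cdot)$ is a non-zero multiple of the section
\[ \delta\cdot\bigl(f_1-f_1(v)\bigr)\bigl(f_2-f_2(v)\bigr). \]
Its divisor therefore contains $A_1+A_2$, where $A_i$ is the divisor of zeros of $f_i-f_i(v)$.

Each $A_i$ is non-empty and reduced, and it moves in a pencil. It cannot be the fibre over $x$, because $h^0(\OO_C(x))=1$. So both $A_1$ and $A_2$ meet the part of $\Fl_E$ over $C\smallsetminus x$. There $\dv q(v,\cdot)$ coincides with $\dv ds(E')$, which is therefore not integral.
\end{Dem}

\begin{Dem}[Proof of Theorem \ref{A}]
Propositions \ref{btod} and \ref{dtoa} give b) $\Rightarrow$ d) $\Rightarrow$ a). A local complete intersection which is regular in codimension at most $3$ is locally factorial \cite[XI, 3.14]{SGA}. This gives c) $\Rightarrow$ b).

For a) $\Rightarrow$ c), write $\theta_\xi$ locally as the determinant of a square matrix computing the cohomology of $E\otimes\xi$. Its cokernel is a maximal Cohen--Macaulay sheaf on $\Theta_\xi$, of rank one since $\Theta_\xi$ is reduced. If $\Theta_\xi$ were locally factorial, this sheaf would be invertible. But its fibre $H^1(E\otimes\xi)$ has dimension at least two for suitable direct sums $E$ of line bundles.
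\end{Dem}

\section{The theta divisor of a general bundle}

From now on $C$ is non-hyperelliptic and $g\ge4$. Let $E$ be a general stable bundle, and put $D=\Theta_E$. Let $P$ be a Poincar\'e bundle on $J\times C$, trivial along $J\times\{x_0\}$ for some $x_0\in C$, and let $p$ be the projection to $J$.

For a reduced effective divisor $\Gamma$ of large degree, put $R_0=p_*(P\otimes E(\Gamma))$ and $R_1=p_*(P\otimes E(\Gamma)|_\Gamma)$. These are vector bundles, and there is an exact sequence
\begin{equation}\label{res}
0\longrightarrow R_0\stackrel{\mu}{\longrightarrow}R_1\longrightarrow N\longrightarrow0,\qquad N=R^1p_*(P\otimes E).
\end{equation}
The divisor $D$ is defined by $\det\mu$. Let $Z\subset J$ be the subscheme defined by the submaximal minors of $\mu$. Its points are the $\xi$ with $h^0(E\otimes\xi)\ge2$. By Grothendieck--Riemann--Roch,
\begin{equation}\label{ch}
\ch N=r[\Theta].
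\end{equation}

\subsection{The singular locus}

\begin{Pro}\label{Z}
The scheme $Z$ is reduced of pure dimension $g-4$, and its support is $\Sing D$. At a general point of each component of $Z$, the divisor $D$ has a local equation $x_1x_4-x_2x_3$. If $g\ge5$, then $Z$ is irreducible. If $g=4$, it consists of $2r^4$ points. As $E$ varies, the schemes $Z$ cover a dense subset of $J$.
\end{Pro}
\begin{Dem}
Let $\mathcal U$ be the stack of bundles $F$ of rank $r$ and degree $r(g-1)$, and put $m=\dim\mathcal U$. Let $\mathcal G$ be the stack of pairs $(F,V)$ with $V\subset H^0(F)$ of dimension two. Let $\mathcal G^\circ$ be the open part where $V\otimes\OO\to F$ is injective. There the Petri map
\[ V\otimes H^0(F^*\otimes K)=\Hom(F,V\otimes K)\longrightarrow\Hom(F,F\otimes K) \]
is injective. So $\mathcal G^\circ$ is smooth of dimension $m-4$.

Outside $\mathcal G^\circ$, the space $V$ generates a line bundle $B\subset F$ of degree $d\ge3$. By Clifford and Riemann--Roch, the pairs $(B,V)$ depend on at most $h^0(B^2)-3\le\max(d-2,\,2d-g-2)$ parameters. For fixed $B$, the bundles $F$ with a subsheaf isomorphic to $B$ form a stack of dimension $m+\chi(B^{-1}\otimes F)-1=m-rd-1$. Hence this part of $\mathcal G$ has dimension at most
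\[ m-\min\bigl((r-1)d+3,\ (r-2)d+g+3\bigr)\le m-6. \]
The fibres of $\mathcal G\to\mathcal U$ over the locus $h^0\ge3$ have dimension at least two. So that locus also has codimension at least $6$.

Consequently, outside codimension $6$ in $\mathcal U$, the divisor $\{h^0>0\}$ is smooth where $h^0=1$, and it has the form $x_1x_4-x_2x_3$ where $h^0=2$. The tensor product map $\M\times J\to\mathcal U$ is smooth. By generic smoothness, the same description holds for $D\subset J$ when $E$ is general. Thus $Z$ has the expected codimension $4$, so it is Cohen--Macaulay. It is smooth in codimension one, so it is normal.

The bundle $R_1$ is a sum of numerically trivial line bundles. The bundle $R_0^*$ is ample. Indeed, embed $E(\Gamma)$ in a sum of line bundles of large degree; then $R_0^*$ is a quotient of a sum of dual Picard bundles, and these are ample \cite{FL}. By the theorem of Fulton and Lazarsfeld \cite{FL}, $Z$ is non-empty, and it is connected if $g\ge5$. Being normal, it is then irreducible.

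By (\ref{ch}) we have $c(N)=\exp(r[\Theta])$. The Porteous formula gives $[Z]=c_2^2-c_1c_3=r^4[\Theta]^4/12$, which has degree $2r^4$ when $g=4$.

Finally, for $(F,V)\in\mathcal G^\circ$, every deformation of the sheaf $F/(V\otimes\OO)$ lifts to $\mathcal G^\circ$, since $\Ext^2$ vanishes on a curve. This sheaf has positive rank, or is torsion of length $2g-2\ge g$, so its determinant moves freely. As $\det(E\otimes\xi)=\xi^r$, the last assertion follows.
\end{Dem}

\subsection{A vanishing lemma}

Choose $\xi_0\in J$ as an origin. Then $P$ defines an Abel--Jacobi embedding $i:C\to\widehat J$ in the dual abelian variety. Put $T=H^0(K)^*$. The normal bundle $\nu$ of $C$ is given by
\[ 0\longrightarrow T_C\longrightarrow T\otimes\OO_C\longrightarrow\nu\longrightarrow0. \]
Max Noether's theorem gives $H^0(\nu)=T$.

\begin{Lem}\label{van}
For $E$ general, $H^0(\End_0E\otimes\nu)=0$.
\end{Lem}
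\begin{Dem}
We first show that $H^0(\lambda\otimes\nu)=0$ for a general line bundle $\lambda$ of degree at most $g-3$. By Serre duality, this means that
\[ H^0(K)\otimes H^0(B)\longrightarrow H^0(K\otimes B) \]
is onto for $B$ general of degree at least $g+1$. In degree $g+1$, the base point free pencil trick shows that the map is injective, and both sides have dimension $2g$. Surjectivity passes from a non-special $B$ to $B(x)$, because the target grows by one dimension and neither $K$ nor $B(x)$ has a base point at $x$. Since $g\ge4$, the vanishing holds in degrees $0$ and $1$.

Let $E_0=L_1\oplus\dots\oplus L_r$, with the $L_j$ general of degree zero and of trivial product. Put $\lambda_{jk}=L_jL_k^{-1}$. Then $H^0(\End_0E_0\otimes\nu)$ consists of the diagonal matrices $(w_1,\dots,w_r)$ with $w_j\in T$ and $\sum w_j=0$.

Fix $x\neq y$ in $C$. For $j<k$, let $e_{jk}\in H^1(\lambda_{jk})$ be the coboundary of a simple pole at $x$, and let $e_{kj}\in H^1(\lambda_{kj})$ be that of a simple pole at $y$. The matrix $e=(e_{jk})$, with zero diagonal, is a first order deformation of $E_0$. The obstruction to extending the section $(w_j)$ along $e$ has entries $\pm(w_j-w_k)e_{jk}$.

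Since $H^0(\lambda_{jk}(x)\otimes\nu)=0$, the entry with $j<k$ vanishes only if $w_j-w_k$ vanishes in $\nu_x$. Likewise the opposite entry vanishes only if $w_j-w_k$ vanishes in $\nu_y$. The tangent lines to $C$ at $x$ and $y$ are distinct in $T$. So no non-zero section extends to first order. The desired vanishing therefore holds at the general point of a smooth curve in $\M$ tangent to $e$.
\end{Dem}

\subsection{Deformations of the sheaf $N$}

Locally, a first order deformation of $N$ is given by a matrix $\mu+\eps\mu'$. It determines a deformation of $D$, with equation $\det\mu+\eps\tr(\mathrm{adj}(\mu)\mu')$. We obtain a map of sheaves on $J$
\[ \delta:\sExt^1(N,N)\longrightarrow\OO_D(D), \]
whose image is $\mathcal I_Z\cdot\OO_D(D)$.

\begin{Lem}\label{ext}
We have $\sHom(N,N)=\OO_D$, and $\delta$ is injective.
\end{Lem}
\begin{Dem}
The divisor $D$ is normal by Proposition \ref{Z}, and $N$ is torsion free of rank one on it. This gives the first assertion. From (\ref{res}) we get the exact sequence
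\[ 0\to\OO_D\to R_1^*\otimes N\to R_0^*\otimes N\to\sExt^1(N,N)\to0. \]
The first three terms have projective dimension one over $\OO_J$. So the last has projective dimension at most three, and it has no associated point of codimension $4$ or more. But $\delta$ is an isomorphism outside $Z$, so its kernel is supported on $Z$. Hence the kernel is zero.
\end{Dem}

\begin{Pro}\label{lift}
Let $(J_\eps,D_\eps)$ be a first order deformation of $(J,D)$ whose local equations $f+\eps h$ satisfy $h\in\mathcal I_Z$. Then $N$ has a flat deformation on $J_\eps$ whose associated divisor is $D_\eps$.
\end{Pro}
\begin{Dem}
The hypothesis does not depend on the local trivializations, since the partial derivatives of $f$ lie in $\mathcal I_Z$. It says that the required deformation exists locally. By Lemma \ref{ext}, this deformation is locally unique up to isomorphism, and its infinitesimal automorphisms form the sheaf $\OO_D$. The obstruction to gluing is therefore a class $\beta\in H^2(\OO_D)$. As $D$ is ample and $g\ge4$, we have $H^2(\OO_D)=H^2(\OO_J)$.

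Let $W$ be a general complete intersection of $g-3$ divisors of $|3D|$. Then $W$ is a smooth threefold, and $B=W\cap D$ is a smooth surface disjoint from $Z$. Since $H^1(\OO_J(3D))=0$, these divisors lift to $J_\eps$. So $B$ lifts to some $B_\eps\subset D_\eps$. Denote the Kodaira--Spencer classes by $\kappa\in H^1(T_J)$ and $\kappa_B\in H^1(T_B)$.

Outside $Z$, the local deformations of $N$ are line bundles on $D_\eps$. Thus $\beta|_B$ is the obstruction to lifting the line bundle $N|_B$ to $B_\eps$. Put
\[ c=c_1(N|_B)-\tfrac12[D]|_B\in H^1(\Omega^1_B). \]
Since $\OO_B(D)$ lifts, $\beta|_B$ is the contraction $\kappa_B\cdot c$, up to a non-zero constant.

By Grothendieck--Riemann--Roch for $B\subset W$, the direct image of $c$ in $W$ is $\ch_2(N)|_W$. This is zero by (\ref{ch}). So $c$ is orthogonal to the restriction of $H^2(J,\CC)$.

Let $\eta$ be a holomorphic $2$-form on $J$. Contracting the identity $\eta|_B\wedge c=0$ with $\kappa_B$ gives
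\[ \int_B\eta\wedge(\kappa_B\cdot c)=\pm\int_B(\kappa\cdot\eta)\wedge c=0. \]
Take $\eta=\bar\beta$. The class of $B$ is a positive multiple of $[\Theta]^{g-2}$, so the Hodge--Riemann relations give $\beta=0$.
\end{Dem}

\subsection{The dual variety}

Put $\mathcal E=i_*(E\otimes\xi_0)$. The Fourier transform of $\mathcal E$ is $N[-1]$. The Fourier functor is an equivalence of derived categories, and it exchanges translations with twists by line bundles of degree zero \cite{M1}.

\medskip
\begin{Dem}[Proof of Theorem \ref{B}]
a) We have $\Ext^1_J(N,N)=\Ext^1_{\widehat J}(\mathcal E,\mathcal E)$, and there is an exact sequence
\[ 0\to H^1(\End E)\to\Ext^1_{\widehat J}(\mathcal E,\mathcal E)\to H^0(\End E\otimes\nu)\to0. \]
By Lemma \ref{van} the last term is $H^0(\nu)=T$, and the translations of $\mathcal E$ map isomorphically onto it. Hence
\[ \Ext^1_J(N,N)=H^1(\End_0E)\oplus\{\text{translations of }N\}\oplus\{\text{twists of }N\}. \]
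Consider the map $\Ext^1_J(N,N)\to H^0(\OO_D(D))$ induced by $\delta$. On the first summand it is $d\theta$. By Lemma \ref{ext} its kernel is $H^1(\OO_D)=H^1(\OO_J)$, which is the third summand. So $d\theta$ is injective. By Proposition \ref{lift}, applied to the trivial deformation of $J$, the image of the map is $H^0(\mathcal I_Z\cdot\OO_D(D))$.

The tangent space of $|r\Theta|$ at $D$ is the kernel of the coboundary map $H^0(\OO_D(D))\to H^1(\OO_J)$. This kernel contains the image of $d\theta$. The translations map isomorphically onto $H^1(\OO_J)$, because $D$ is ample. The image of $d\theta$ is therefore $H^0(\mathcal I_Z(D))$ modulo the equation of $D$. Since $Z$ is reduced, this proves a).

b) By a), the hyperplanes tangent to $\overline M$ at $D$ form the linear span of $\varphi(Z)$. They form a projective space of dimension $(r^g-1)-(n+1)$.

c) Let $M^\circ$ be a dense open set of stable bundles on which a) holds. By Proposition \ref{Z}, a general $\xi\in J$ lies in $\Sing\Theta_E$ for a family of bundles $E\in M^\circ$ of dimension $n-4$. So $\varphi(J)\subset\overline M{}^*$, and the fibre of the conormal variety over $\varphi(\xi)$ has dimension at least $n-4$.

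Suppose that $\varphi(\xi)$ is a smooth point of $\overline M{}^*$. By biduality, the conormal variety is a projective bundle over the smooth locus of $\overline M{}^*$. So a general point of $\overline M{}^*$ is a hyperplane tangent along a subvariety of $\theta(M^\circ)$ of dimension at least $n-4$. Theorem \ref{A} then gives $\overline M{}^*=\varphi(J)$. This contradicts b), because for $g\ge4$
\[ (r^g-2-n)-g=r^2(r^{g-2}-g+1)-3>0. \]
\end{Dem}

\subsection{The Andreotti--Mayer locus}

A tangent vector of $\mathcal P$ at $(J,D)$ is a first order deformation $(J_\eps,D_\eps)$. Let $\mathcal T$ be the subspace of those which satisfy the hypothesis of Proposition \ref{lift}.

\begin{Pro}\label{bound}
We have $\dim\mathcal T\le3g-3+n$.
\end{Pro}
\begin{Dem}
By Theorem \ref{B} a), the vectors of $\mathcal T$ with $J_\eps$ trivial form a space of dimension $n$. The class of $J_\eps$ corresponds, by a linear isomorphism, to the class $\hat\kappa\in H^1(T_{\widehat J})$ of the dual abelian scheme $\widehat J_\eps$. So it suffices to show that $\hat\kappa$ lies in a fixed subspace of dimension $3g-3$.

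By Proposition \ref{lift}, $N$ deforms on $J_\eps$. Apply the inverse Fourier transform over $\CC[\eps]$ \cite{M2}. The result is a perfect complex whose derived restriction to $\widehat J$ is $\mathcal E$. It is therefore a flat deformation of $\mathcal E$ on $\widehat J_\eps$.

The local deformations of $C$ in $\widehat J_\eps$ form a torsor under $\nu$. The isomorphism classes of local deformations of $\mathcal E$ form a torsor under $\sExt^1(\mathcal E,\mathcal E)=\End E\otimes\nu$. A local deformation of $C$ carries a locally free lift of $E\otimes\xi_0$, which is locally unique. So the second torsor is induced from the first by the map $\nu\to\End E\otimes\nu$.

The second torsor has a global section, and this map is split by the trace. Hence the first torsor is trivial. Its class is the image of $\hat\kappa$ under
\[ H^1(T_{\widehat J})\stackrel{\sim}{\longrightarrow}H^1(C,T\otimes\OO_C)\longrightarrow H^1(\nu). \]
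So $\hat\kappa$ lies in the image of $H^1(T_C)$, as required.
\end{Dem}

\begin{Dem}[Proof of Theorem \ref{C}]
We work with germs at $(J,D)$. By the infinitesimal Torelli theorem and Theorem \ref{B} a), the deformations of $(C,E)$ give a submanifold $\mathcal J\subset\mathcal P$ of dimension $3g-3+n$. The smooth points of the determinantal scheme $Z$ persist under these deformations, so $\mathcal J\subset\Sigma$.

Let $\xi\in Z$ be a point where $D$ has the equation $x_1x_4-x_2x_3$ in coordinates $x_1,\dots,x_g$. Extend these coordinates to the nearby abelian varieties, and consider the slice $x_5=\dots=x_g=0$. On this slice, the equation of a nearby divisor has a unique critical point near $\xi$. Its critical value is a holomorphic function $c_\xi$ on $\mathcal P$. The differential of $c_\xi$ sends the deformation $f+\eps h$ to $h(\xi)$.

We claim that $c_\xi$ vanishes on $\Sigma$.

\smallskip\noindent{\it Case 1: $g=4$.} A nearby divisor has at most one singular point near each of the $2r^4$ nodes of $D$, and no other singular point. If it belongs to $\Sigma$, it must have one near each node.

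\smallskip\noindent{\it Case 2: $g\ge5$.} Let $\Sigma_1$ be an irreducible component of $\Sigma$. The relative singular locus is proper over $\Sigma_1$. It has a component $\mathcal Z$ of dimension at least $\dim\Sigma_1+g-4$ which maps onto $\Sigma_1$. The central fibre of $\mathcal Z$ has dimension at least $g-4$. As $Z$ is irreducible, this fibre is all of $Z$.

The intersection of $\mathcal Z$ with the slice thus has dimension at least $\dim\Sigma_1$ at $\xi$, and $\xi$ is isolated in its central fibre. So this intersection maps onto the germ $\Sigma_1$, and $c_\xi=0$ on $\Sigma_1$.

\smallskip
This proves the claim. Since $Z$ is reduced, finitely many of the differentials $dc_\xi$ cut out $\mathcal T$. By Proposition \ref{bound}, the Zariski tangent space of $\Sigma$ has dimension at most $3g-3+n=\dim\mathcal J$. Hence $\Sigma=\mathcal J$ near $(J,D)$. Restricting to the fibre $|r\Theta|$ gives the last assertion.
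\end{Dem}

\begin{thebibliography}{BNR}

\bibitem[AM]{AM} A. Andreotti, A. Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).

\bibitem[BL]{BL} A. Beauville, Y. Laszlo, \emph{Conformal blocks and generalized theta functions}, Comm. Math. Phys. 164 (1994).

\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. reine angew. Math. 398 (1989).

\bibitem[BV]{BV} S. Brivio, A. Verra, \emph{Pl\"ucker forms and the theta map}, Amer. J. Math. 134 (2012).

\bibitem[CT]{CT} S. Casalaina-Martin, M. Teixidor i Bigas, \emph{Singularities of Brill--Noether loci for vector bundles on a curve}, arXiv:0710.2480.

\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).

\bibitem[Gr]{Gr} M. Green, \emph{Quadrics of rank four in the ideal of a canonical curve}, Invent. Math. 75 (1984).

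\bibitem[HH]{HH} G. H. Hitching, M. Hoff, \emph{Tangent cones to generalised theta divisors and generic injectivity of the theta map}, arXiv:1610.03456.

\bibitem[HR]{HR} J.-M. Hwang, S. Ramanan, \emph{Hecke curves and Hitchin discriminant}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[K]{K} G. Kempf, \emph{Toward the inversion of abelian integrals I}, Ann. of Math. 110 (1979).

\bibitem[La]{La} Y. Laszlo, \emph{Un th\'eor\`eme de Riemann pour les diviseurs th\^eta sur les espaces de modules de fibr\'es stables sur une courbe}, Duke Math. J. 64 (1991).

\bibitem[LS]{LS} Y. Laszlo, C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

\bibitem[M1]{M1} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[M2]{M2} S. Mukai, \emph{Fourier functor and its application to the moduli of bundles on an abelian variety}, Adv. Stud. Pure Math. 10 (1987).

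\bibitem[NR1]{NR1} M. S. Narasimhan, S. Ramanan, \emph{Geometry of Hecke cycles I}, in: C. P. Ramanujam, a tribute, Tata Inst. Fund. Res., 1978.

\bibitem[NR2]{NR2} M. S. Narasimhan, S. Ramanan, \emph{$2\theta$-linear systems on abelian varieties}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Inst. Fund. Res., 1987.

\bibitem[Ng]{Ng} Q. M. Nguyen, \emph{The moduli space of rank-3 vector bundles with trivial determinant over a curve of genus 2 and duality}, arXiv:math/0408318.

\bibitem[O]{O} A. Ortega, \emph{Sur l'espace des modules des fibr\'es vectoriels de rang 3 sur une courbe de genre 2 et la cubique de Coble}, thesis, Universit\'e de Nice, 2003.

\bibitem[P]{P} C. Pauly, \emph{Self-duality of Coble's quartic hypersurface and applications}, Michigan Math. J. 50 (2002).

\bibitem[R]{R} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).

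\bibitem[SGA]{SGA} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem[SV]{SV} R. Smith, R. Varley, \emph{Deformations of theta divisors and the rank 4 quadrics problem}, Compositio Math. 76 (1990).

\end{thebibliography}
\end{document}
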